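\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.3in,right=1.3in,bottom=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{innerthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
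\newcommand{\fN}{\mathfrak{N}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{A Ferrero--Washington theorem for Bianchi modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a cuspidal newform of weight two over an imaginary quadratic field $K$, ordinary at a prime $\fp$. We prove that the $p$-adic $L$-function of $f$ on the ray class group of conductor $\fp^\infty$ has non-zero reduction. No hypothesis is made on $K$, on $\fp$, on the level, or on the residual representation. It follows that the analytic $\mu$-invariant of every such form vanishes in the split prime $\Z_5$-extensions of $\Q(i)$ and the split prime $\Z_7$-extensions of $\Q(\sqrt{-3})$. In these two cases we also prove that $\mu=0$ on every branch of the two-variable $p$-adic $L$-function. The proofs rest on the fact, established here, that modular symbols whose denominators are powers of a single prime generate all periods.
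\end{abstract}

\maketitle

\section{Introduction}

We start from the case of $\GL_1$. Let $p$ be an odd prime and $\varphi\neq 1$ an even Dirichlet character whose conductor is not divisible by $p^2$. The Kubota--Leopoldt $p$-adic $L$-function of $\varphi$ is given by a power series $F(X,\varphi)\in\Z_p[\varphi][[X]]$. The main conjecture identifies the ideal that it generates with the characteristic ideal of an Iwasawa module. This is a theorem of Mazur and Wiles \cite{MW}, and Lafferty \cite{La}, extending work of Ohta, has given a short proof using ordinary $\Lambda$-adic forms. The main conjecture does not tell us whether the Iwasawa module is finitely generated over $\Z_p$. For that one needs a second theorem.

\begin{theorem}[Ferrero--Washington \cite{FW}]
Some coefficient of $F(X,\varphi)$ is a unit. That is, its $\mu$-invariant is zero.
\end{theorem}

Sinnott \cite{Si} found another proof, which Gillard \cite{Gi} and Schneps \cite{Sc} adapted to the $\Z_p$-extension of an imaginary quadratic field that is ramified at only one of two primes above $p$. Sinnott's method uses the fact that the relevant measure comes from a rational function on an algebraic group.

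For cusp forms on $\GL_2$ no such description is known. Over $\Q$ the expected statement is Greenberg's conjecture \cite[Conjecture 1.11]{Gr}. Greenberg and Vatsal \cite{GV} proved it at certain Eisenstein primes by reducing to the theorem above. For a fixed elliptic curve and all sufficiently large ordinary primes, Chakravarthy \cite{Ch} showed that $\mu\leq 1$ by bounding the size of modular symbols, and the recent preprint \cite{Pre} obtains $\mu=0$ in that range. Kim and Sun \cite{KS} proposed to study $\mu$-invariants by asking whether modular symbols with $p$-power denominators generate the homology of modular curves. Following this approach over imaginary quadratic fields, Kwon \cite{Kw} showed that for certain Bianchi newforms, and a positive proportion of ordinary primes, some branch of the $p$-adic $L$-function has $\mu=0$. This is the closest earlier result to ours. For forms arising from $\Q$ by base change there is also Vatsal's theorem in the anticyclotomic direction \cite{Vat}.

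In this paper we prove the conclusion of Kwon's theorem for every Bianchi newform of weight two at every ordinary prime. For suitable $K$ and $\fp$ there is only one branch, and we obtain an analogue of the theorem of Gillard and Schneps that holds for all ordinary forms at once.

\subsection{Main results}

Let $K$ be an imaginary quadratic field and $\fp$ a prime of $K$ above $p$. Let $f$ be a cuspidal newform over $K$ of weight two, level $\fN$ and any nebentypus. Let $\cO$ be the ring of integers of a sufficiently large finite extension of $\Q_p$, and $\fm$ its maximal ideal. Suppose that $f$ is ordinary at $\fp$. Its $p$-adic $L$-function $\cL_\fp(f)$ is then a measure on the ray class group
\[
\Cl(\fp^\infty)\cong\Delta\times\Gamma,\qquad \Delta\text{ finite},\quad \Gamma\cong\Z_p^{[K_\fp:\Q_p]}.
\]
We normalize it so that the periods of $f$ over closed cycles at level $U_1(\fN)$ generate $\cO$; see Section \ref{secMS}. Over $\Q$, this would correspond to choosing the $X_1(N)$-optimal curve in an isogeny class. Each character of $\Delta$ determines a branch of $\cL_\fp(f)$, which is a measure on $\Gamma$.

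\begin{customthm}{\ref{main}}
The measure $\cL_\fp(f)$ takes values in $\cO$ and is non-zero modulo $\fm$. In particular, if $p\nmid\#\Delta$, then some branch of $\cL_\fp(f)$ has $\mu=0$.
\end{customthm}

Here $p$ may be $2$, the prime $\fp$ may divide the level, and $f$ may be congruent to an Eisenstein series.

\begin{customcor}{\ref{special}}
Suppose that $\Delta=1$. Then $\mu(\cL_\fp(f))=0$ for every $\fp$-ordinary $f$. This applies to every prime $\fp$ above $p$ in the following cases:
\[
\begin{array}{c|ccccc}
K&\Q(i)&\Q(\sqrt{-3})&\Q(\sqrt{-2})&\Q(\sqrt{-7})&\Q(\sqrt{-11})\\ \hline
p&2,\ 5&2,\ 3,\ 7&2,\ 3&2&3
\end{array}
\]
\end{customcor}

Elliptic curves over $\Q(i)$ and $\Q(\sqrt{-3})$ are modular \cite{CN}. So the corollary shows, for instance, that every non-CM elliptic curve over $\Q(i)$ with good ordinary or multiplicative reduction at $2+i$ has analytic $\mu$-invariant zero in the $\Z_5$-extension ramified only at $2+i$.

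When $p$ splits and $f$ is ordinary at both primes above $p$, there is a two-variable $p$-adic $L$-function $\cL_p(f)$ on $\Cl(p^\infty)$. In the two cases below it has $p-1$ branches, and we can treat each of them.

\begin{customthm}{\ref{twovar}}
Let $(K,p)$ be $(\Q(i),5)$ or $(\Q(\sqrt{-3}),7)$, and suppose that $f$ is ordinary at both primes above $p$. Then $\cL_p(f)$ takes values in $\cO$, and every branch of it has $\mu=0$.
\end{customthm}

It follows that in these cases $\mu$ vanishes along all but finitely many $\Z_p$-extensions of $K$ (Corollary \ref{lines}).

These results come from a statement about modular symbols that involves no Hecke operators and allows torsion coefficients. A modular symbol $\phi$ has a module of periods $P_\fN(\phi)$ and Mazur--Tate functions $\theta_n$ on $\Cl(\fp^n)$. If $K$ has class number one and $\fp=(\pi)$, the values of $\theta_n$ are the values of $\phi$ on the paths $\{a/\pi^n,\infty\}$ with $a$ prime to $\pi$.

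\begin{customthm}{\ref{generation}}
Suppose that $\fp\nmid\fN$, and let $\phi$ be a modular symbol of level $\fN$. Then $P_\fN(\phi)$ is generated by the differences $\theta_n(y)-\theta_n(y')$, where $n\geq1$ and $y,y'\in\Cl(\fp^n)$ have the same image in the class group of $K$.
\end{customthm}

The idea is as follows. By letting the lattice at $\fp$ vary, we turn $\phi$ into a cocycle on a congruence subgroup of $\SL_2(O_K[1/\fp])$. This device is familiar from the proof of Ihara's lemma \cite{Ri} and from Darmon's work \cite{Da}. By a theorem of Vaserstein, that group is generated by its upper and lower unipotent matrices. The cocycle is therefore determined by its value on the single path $\{0,\infty\}$, which is a function on lattices that records all the $\theta_n$. If the differences above vanish, a four-term relation shows that this function is a sum of two functions, each invariant under one of the two unipotent groups. The cocycle is then a coboundary.

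These results fall short of Greenberg's conjecture itself. When $\Delta\neq1$ we cannot in general say which branch in Theorem \ref{main} has $\mu=0$. Nor can we show that the cyclotomic $\Z_p$-extension is not among the finitely many exceptions in Corollary \ref{lines}. All of our statements concern analytic $\mu$-invariants.

\subsection{Outline}

Section \ref{secGEN} contains the group theory. In Section \ref{secVAN} we prove two criteria for an equivariant symbol to have trivial periods. We apply them to Bianchi modular symbols in Section \ref{secMS} and to $p$-adic $L$-functions in Section \ref{secL}. Section \ref{secTWO} treats the two-variable case.

\subsection{Notation and conventions}

We write $O_K$ for the ring of integers of $K$, $\widehat O_K$ for its profinite completion, and $\A$ for the finite adeles of $K$. The completion $K_\fp$ has ring of integers $O_\fp$, uniformizer $\varpi$, normalized valuation $v$, and residue field of order $q$. We let $R$ be the ring of elements of $K$ that are integral outside $\fp$. We put
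\[
n^+(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
n^-(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\quad
t(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
g_n=\begin{pmatrix}\varpi^n&1\\0&1\end{pmatrix}\in\GL_2(K_\fp).
\]
Matrices act on column vectors, with standard basis $e_1,e_2$. The line through a vector $x$ is $[x]$, so that $\infty=[e_1]$ and $0=[e_2]$. We let $D$ be the group of divisors of degree zero on $\mathbb P^1(K)$, and write $\{P,Q\}=(Q)-(P)\in D$.

\section{Congruence subgroups and unipotent matrices}\label{secGEN}

In this section we put Vaserstein's theorem in the form that we need. Let $B$ be either $O_K$ or $R$. For non-zero fractional ideals $\fb,\fc$ of $B$ with $\fb\fc\subseteq B$, set
\[
G(\fb,\fc)=\left\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\SL_2(K):\ b\in\fb,\ c\in\fc,\ a,d\in1+\fb\fc\right\}.
\]
Let $E(\fb,\fc)$ be the subgroup generated by $n^+(\fb)$ and $n^-(\fc)$. We denote by $\SL_2(B,I)$ the principal congruence subgroup of level $I$.

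\begin{lemma}\label{dense}
For every non-zero ideal $I$ of $B$ we have $G(\fb,\fc)\subseteq E(\fb,\fc)\cdot\SL_2(B,I)$.
\end{lemma}

\begin{proof}
For a prime $\fq$ of $B$, let $G_\fq\subset\SL_2(K_\fq)$ be defined by the same conditions as $G(\fb,\fc)$. We claim that $n^+(\fb_\fq)$ and $n^-(\fc_\fq)$ generate $G_\fq$. After conjugating by a diagonal matrix we may assume that $\fb_\fq=O_\fq$. If $\fc_\fq=O_\fq$ as well, the claim is standard. Otherwise $d$ is a unit for every element of $G_\fq$, and
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}=n^+(b/d)\,\diag(d^{-1},d)\,n^-(c/d).
\]
The same identity, applied to $n^-(d-1)n^+(1)$, shows that $\diag(d^{-1},d)$ lies in the group generated by $n^+(\fb_\fq)$ and $n^-(\fc_\fq)$. This proves the claim.

Now $\fb$ is dense in $\prod_\fq\fb_\fq$, and likewise for $\fc$. Hence $E(\fb,\fc)$ is dense in $\prod_\fq G_\fq$. The elements of this product that are integral and congruent to $1$ modulo $I$ form an open subgroup, and the lemma follows.
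\end{proof}

\begin{theorem}[\cite{Vas}, \cite{Li}, \cite{BMS}]\label{vas}
Let $S$ be a finite set of places of a number field that contains the infinite places and at least one finite place. For non-zero ideals $I_1,I_2$ of the ring of $S$-integers, we have $E(I_1,I_2)=G(I_1,I_2)$.
\end{theorem}

Vaserstein's theorem, whose proof was completed by Liehl, identifies $G(I_1,I_2)/E(I_1,I_2)$ with the relative group $SK_1$ of the ideal $I_1I_2$ whenever there are infinitely many $S$-units. By the theorem of Bass, Milnor and Serre, that group is trivial unless all places in $S$ are complex.

\begin{cor}\label{EG}
If $B=R$, then $E(\fb,\fc)=G(\fb,\fc)$.
\end{cor}

\begin{proof}
Let $I=\fb\cap\fc\cap R$. Then $\SL_2(R,I^2)\subseteq G(I,I)=E(I,I)\subseteq E(\fb,\fc)$. Now apply Lemma \ref{dense}.
\end{proof}

\section{Symbols with trivial periods}\label{secVAN}

Throughout this section we fix a group $G=G(\fb,\fc)$ attached to fractional ideals of $R$, and an abelian group $A$.

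\begin{definition}
Let $X$ be a set on which $\SL_2(K_\fp)$ acts. A $G$-symbol on $X$ is a map $\Phi:D\times X\to A$, additive in the first variable, such that $\Phi(\gamma\delta,\gamma x)=\Phi(\delta,x)$ for all $\gamma\in G$. We write
\[
F_\Phi(x)=\Phi(\{0,\infty\},x).
\]
We say that $\Phi$ has trivial periods if $\Phi(\{\infty,\gamma\infty\},x)=0$ whenever $\gamma\in G$ fixes $x$.
\end{definition}

\begin{lemma}\label{split}
Suppose that $F_\Phi=F^++F^-$, where $F^\pm:X\to A$ is invariant under $n^\pm(K_\fp)$. Then $\Phi$ has trivial periods.
\end{lemma}

\begin{proof}
Let $G$ act on functions $F:X\to A$ by $(\gamma F)(x)=F(\gamma^{-1}x)$. Then $z(\gamma)=\Phi(\{\infty,\gamma\infty\},\,\cdot\,)$ is a $1$-cocycle. If $\gamma\in n^+(\fb)$, then $z(\gamma)=0=\gamma F^+-F^+$. If $\gamma\in n^-(\fc)$, then $\{\infty,\gamma\infty\}=\gamma\{0,\infty\}-\{0,\infty\}$, and so
\[
z(\gamma)=\gamma F_\Phi-F_\Phi=\gamma F^+-F^+.
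\]
By Corollary \ref{EG}, we have $z(\gamma)=\gamma F^+-F^+$ for all $\gamma\in G$. This function vanishes at every fixed point of $\gamma$.
\end{proof}

We now give two conditions under which such a decomposition exists.

\subsection{Symbols on lattices}

\begin{prop}\label{spherical}
Let $X$ be the set of $O_\fp$-lattices in $K_\fp^2$, and let $\Phi$ be a $G$-symbol on $X$. If $F_\Phi$ is invariant under $t(O_\fp^\times)$, then $\Phi$ has trivial periods.
\end{prop}

\begin{proof}
For a lattice $M=gO_\fp^2$ put $d(M)=v(\det g)$. For a non-zero vector $x$, let $m_M(x)$ be the least integer $m$ with $\varpi^mx\in M$. By the Iwasawa decomposition, every lattice can be written as
\begin{equation}\label{iwasawa}
M=\diag(y_1,y_2)\,g_nO_\fp^2\qquad(y_1,y_2\in K_\fp^\times,\ n\geq0).
\end{equation}
For this lattice,
\[
m_M(e_1)=v(y_1)+n,\qquad m_M(e_2)=v(y_2)+n,\qquad d(M)=v(y_1)+v(y_2)+n.
\]
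These three integers therefore determine $M$ up to the action of $t(O_\fp^\times)$, and a triple $(i,j,d)$ occurs exactly when $i+j\geq d$. So there are functions $h_d$ on $\{(i,j)\in\Z^2:i+j\geq d\}$ with $F_\Phi(M)=h_{d(M)}(m_M(e_1),m_M(e_2))$. If $x$ and $y$ are the two columns of a matrix in $G$, equivariance gives
\begin{equation}\label{columns}
\Phi(\{[y],[x]\},M)=h_{d(M)}\big(m_M(x),m_M(y)\big).
\end{equation}

Fix $i,j,d$ with $i+j\geq d$, and write $h=h_d$. We claim that
\begin{equation}\label{square}
h(i+1,j+1)-h(i+1,j)=h(i,j+1)-h(i,j).
\end{equation}
Since $\fb$ is dense in $K_\fp$, we may choose $b\in\fb$ with $v(b)=i-j$. Choose $\eta\in R^\times$ with $\eta\equiv1\pmod{b\fc}$ and $k:=v(\eta)\geq2$; a suitable power of a generator of a principal power of $\fp$ will do. Then $c=(1-\eta)/b$ lies in $\fc$, and $v(c)=j-i$. Put
\[
x=e_1+ce_2,\qquad y=be_1+e_2 .
\]
The four matrices with columns $(e_1,e_2)$, $(e_1,y)$, $(x,e_2)$ and $(\eta^{-1}x,y)$ lie in $G$. In $D$ we have
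\[
\{0,\infty\}-\{[y],\infty\}-\{0,[x]\}+\{[y],[x]\}=0.
\]
Hence, for every lattice $M$ with $d(M)=d$, and with $m=m_M$, equation \eqref{columns} gives
\begin{equation}\label{four}
h(m(e_1),m(e_2))-h(m(e_1),m(y))-h(m(x),m(e_2))+h(m(x)+k,m(y))=0.
\end{equation}
We apply this to two lattices.

First let $M=\varpi^{d-j}O_\fp e_1\oplus\varpi^jO_\fp e_2$. Then $m(e_2)=j$, $m(y)=\max(d-i,j)=j$, and $m(x)=\max(d-j,i)=i$. The first two terms of \eqref{four} cancel, and we obtain
\begin{equation}\label{periodic}
h(i+k,j)=h(i,j).
\end{equation}

Next put $f_1=\varpi^{i+1}e_1$ and $f_2=\varpi^jy$, and let
\[
M=O_\fp f_1\oplus O_\fp\,\varpi^{d-i-j-1}(f_1+f_2).
\]
Again $d(M)=d$. A vector $z_1f_1+z_2f_2$ lies in $M$ if and only if $z_1-z_2\in O_\fp$ and $v(z_2)\geq d-i-j-1$. The last bound is negative, so
\[
m(z_1f_1+z_2f_2)=-\min(v(z_1),v(z_2))\qquad\text{whenever }v(z_1)\neq v(z_2).
\]
Using $e_2=y-be_1$ and $x=\eta e_1+cy$, together with $k\geq 2$, we find that
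\[
m(e_1)=i+1,\qquad m(y)=j,\qquad m(e_2)=j+1,\qquad m(x)=i.
\]
Substituting these in \eqref{four} and using \eqref{periodic}, we get \eqref{square}.

By \eqref{square}, the difference $h_d(i,j+1)-h_d(i,j)$ is the same for all $i\geq d-j$. Choose $h_d^-:\Z\to A$ so that this difference equals $h_d^-(j+1)-h_d^-(j)$. Then $h_d(i,j)-h_d^-(j)$ is the same for all $j\geq d-i$; call it $h_d^+(i)$. The functions
\[
F^+(M)=h^+_{d(M)}(m_M(e_1)),\qquad F^-(M)=h^-_{d(M)}(m_M(e_2))
\]
satisfy the hypotheses of Lemma \ref{split}, because $n^+(K_\fp)$ fixes $e_1$ and $n^-(K_\fp)$ fixes $e_2$.
\end{proof}

\subsection{Symbols satisfying a distribution relation}

Let $r\geq1$, and let $V_r$ be the group of matrices in $\GL_2(O_\fp)$ whose bottom row is congruent to $(0,1)$ modulo $\fp^r$.

\begin{prop}\label{ordinary}
Let $\Phi$ be a $G$-symbol on $X=\GL_2(K_\fp)/V_r$, and suppose that $F=F_\Phi$ satisfies
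\begin{enumerate}
\item[$(i)$] $F(g)=\sum_{b\in O_\fp/\fp}F\big(g\sm{\varpi}{b}{0}{1}\big)$ for all $g$,
\item[$(ii)$] $F(\diag(y_1,y_2)g_n)=0$ for all $y_1,y_2\in K_\fp^\times$ and all $n\geq1$.
\end{enumerate}
Then $\Phi$ has trivial periods.
\end{prop}

\begin{proof}
Let $\mathcal B(g)\subset\mathbb P^1(K_\fp)$ be the image of $O_\fp$ under the M\"obius transformation $g$. Iterating $(i)$ gives
\begin{equation}\label{iterate}
F(g)=\sum_{b\in O_\fp/\fp^j}F\big(g\,n^+(b)\,t(\varpi^j)\big)\qquad(j\geq0),
\end{equation}
and the sets $\mathcal B(g\,n^+(b)t(\varpi^j))$ partition $\mathcal B(g)$.

We first show that $F(g)=0$ if $\mathcal B(g)$ contains neither $0$ nor $\infty$. In this case, for each $b\in O_\fp$ both entries in the second column of $g\,n^+(b)$ are non-zero. So we can write
\[
g\,n^+(b)=\diag(y_1,y_2)\begin{pmatrix}w&1\\0&1\end{pmatrix}n^-(c),
\]
where $w\neq 0$ and $c$ depend continuously on $b$, and are therefore bounded. It follows that
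\[
g\,n^+(b)\,t(\varpi^j)=\diag(y_1,y_2)\begin{pmatrix}w\varpi^j&1\\0&1\end{pmatrix}n^-(c\varpi^j).
\]
When $j$ is large, this lies in $\diag(y_1,y_2)g_nV_r$ with $n=j+v(w)\geq1$, for every $b$. Thus $F(g)=0$ by $(ii)$ and \eqref{iterate}.

Now define $F^+(g)=0$ if $\infty\notin\mathcal B(g)$. Otherwise let $b\in O_\fp$ be the point with $g\cdot b=\infty$, and set
\[
F^+(g)=F\big(g\,n^+(b)\,t(\varpi^j)\big)\qquad(j\gg0).
\]
The right side is independent of large $j$, by $(i)$ and the previous paragraph. Define $F^-$ in the same way with $0$ in place of $\infty$. Taking $j$ large in \eqref{iterate}, we see that $F=F^++F^-$.

We check that $F^+$ is a function on $X$. An element $u\in V_r$ maps $O_\fp$ onto itself, so $\mathcal B(gu)=\mathcal B(g)$. Suppose that $g\cdot b=\infty$ with $b\in O_\fp$, and put $b'=u^{-1}\cdot b$. Then $u'=n^+(-b)\,u\,n^+(b')$ lies in $V_r$ and fixes $0$, so it is lower triangular. Hence $t(\varpi^{-j})u't(\varpi^j)\in V_r$, and $F^+(gu)=F^+(g)$.

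Finally, let $\nu\in n^+(K_\fp)$. Then $\nu g\cdot b=\infty$ if and only if $g\cdot b=\infty$. When this holds, $g'=g\,n^+(b)$ sends $0$ to $\infty$, so $\nu g'=g'n^-(c)$ for some $c\in K_\fp$. Thus $\nu g't(\varpi^j)=g't(\varpi^j)n^-(c\varpi^j)$, and $F^+(\nu g)=F^+(g)$. The same two arguments apply to $F^-$ and $n^-(K_\fp)$. We conclude by Lemma \ref{split}.
\end{proof}

\section{Bianchi modular symbols}\label{secMS}

In this section $L$ is a finite extension of $\Q_\ell$ for some prime $\ell$, with ring of integers $\cO$, maximal ideal $\fm$ and residue field $\F$. We define modular symbols and their periods, and then prove the generation theorem.

\subsection{Symbols and periods}

For a non-zero ideal $\fN$ of $O_K$, let $U_1(\fN)$ be the group of matrices in $\GL_2(\widehat O_K)$ whose bott row is congruent to $(0,1)$ modulo $\fN$. Let $A$ be an $\cO$-module. By a \emph{modular symbol of level $\fN$} with values in $A$ we mean a map
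\[
\phi:\GL_2(\A)/U_1(\fN)\to\mathrm{Hom}(D,A)
\]
such that $\phi(\gamma g)(\gamma\delta)=\phi(g)(\delta)$ for all $\gamma\in\GL_2(K)$, and such that the center acts on $\phi$ through a character $\varepsilon:\A^\times/K^\times\to\cO^\times$ of conductor dividing $\fN$.

For $g\in\GL_2(\A)$ put $\Gamma_g=\SL_2(K)\cap gU_1(\fN)g^{-1}$. Then $\phi(g)$ is $\Gamma_g$-invariant, so
\[
c_g(\gamma)=\phi(g)(\{P,\gamma P\})
\]
is independent of $P\in\mathbb P^1(K)$ and defines a homomorphism $c_g:\Gamma_g\to A$. It vanishes on unipotent elements, as these have a fixed point. The \emph{period module} $P_\fN(\phi)$ is the $\cO$-submodule of $A$ generated by the images of all the $c_g$. The image of $c_g$ depends only on the double coset $\GL_2(K)\,g\,U_1(\fN)$. By strong approximation these double cosets correspond to the ideal classes of $K$, and each of them contains a matrix $t(y)$ with $y\in\A^\times$ and $y_\fp=1$.

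Let $f$ be a cuspidal newform over $K$ of weight two and level $\fN$, and suppose that $L$ contains its Hecke eigenvalues. The Eichler--Shimura--Harder isomorphism attaches to $f$ an $L$-valued modular symbol $\phi_f$ with the same eigenvalues, unique up to a scalar, whose class in first cohomology is non-zero \cite{Har,Wi}. The groups $\Gamma_g$ are finitely generated, so $P_\fN(\phi_f)$ is a non-zero fractional ideal of $\cO$. We always scale $\phi_f$ so that
\[
P_\fN(\phi_f)=\cO.
\]

For any modular symbol $\phi$, we set
\[
W_\phi(g)=\phi(g)(\{0,\infty\}),\qquad\theta_n(y)=W_\phi(t(y)g_n)\quad(y\in\A^\times,\ n\geq0).
\]
The value $\theta_n(y)$ depends only on the class of $y$ in the ray class group $\Cl(\fp^n)$. If $\phi=\phi_f$ and $\chi$ has conductor $\fp^n$, then $\sum_{y\in\Cl(\fp^n)}\chi(y)\theta_n(y)$ is the algebraic part of the corresponding twisted value of the $L$-function of $f$ at $s=1$ \cite{Ha,Wi}.

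\begin{lemma}\label{differences}
Let $\fp^r$, with $r\geq0$, be the exact power of $\fp$ dividing $\fN$. Suppose that $h\in\GL_2(\A)$ is diagonal at $\fp$, and that $u\in O_\fp^\times$ is congruent to $1$ modulo $\fp^r$. Then for all $n\geq0$,
\[
W_\phi(h\,t(u)g_n)-W_\phi(hg_n)\in P_\fN(\phi).
\]
\end{lemma}

\begin{proof}
With $c=u^{-1}-1$ we have
\[
n^+(u-1)\,g_n=t(u)g_n\,t(u^{-1}),\qquad n^-(c)\,g_n=t(u)g_n\begin{pmatrix}1&0\\c\varpi^n&u^{-1}\end{pmatrix}.
\]
In each identity the last factor lies in $U_1(\fN)$. Put $g=hg_n$. Since $h_\fp$ normalizes $n^\pm(K_\fp)$ and $K$ is dense in $\A$, there are $\gamma^\pm\in n^\pm(K)$ with $\gamma^\pm gU_1(\fN)=h\,t(u)g_nU_1(\fN)$. Then $\gamma=(\gamma^-)^{-1}\gamma^+$ lies in $\Gamma_g$. As $\gamma^-$ fixes $0$ and $\gamma^+$ fixes $\infty$,
\[
W_\phi(h\,t(u)g_n)=W_\phi(\gamma^-g)=\phi(g)(\{0,\gamma\infty\})=W_\phi(g)+c_g(\gamma).\qedhere
\]
\end{proof}

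\subsection{The generation theorem}

Write $\fN=\mathfrak n\fp^r$ with $\fp\nmid\mathfrak n$. Let $y\in\A^\times$ satisfy $y_\fp=1$, and let $\fb$ be the fractional ideal of $R$ that it generates. The matrices in $\SL_2(K)$ that lie in $t(y)U_1(\fN)t(y)^{-1}$ at all primes other than $\fp$ form the group $G=G(\fb,\fb^{-1}\mathfrak n)$. Hence
\begin{equation}\label{Phiy}
\Phi_y(\delta,g)=\phi(t(y)g)(\delta)\qquad(g\in\GL_2(K_\fp))
\end{equation}
is a $G$-symbol. It is defined on the set of lattices if $r=0$, and on $\GL_2(K_\fp)/V_r$ if $r\geq1$. The stabilizer in $G$ of the identity coset is $\Gamma_{t(y)}$. So if every $\Phi_y$ has trivial periods, then $P_\fN(\phi)=0$.

\begin{theorem}\label{generation}
Suppose that $\fp\nmid\fN$, and let $\phi$ be a modular symbol of level $\fN$. Then $P_\fN(\phi)$ is generated by the differences $\theta_n(y)-\theta_n(y')$, where $n\geq1$ and $y,y'\in\Cl(\fp^n)$ have the same image in the class group of $K$.
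\end{theorem}

\begin{proof}
The differences in question are the elements $\theta_n(yu)-\theta_n(y)$ with $u\in O_\fp^\times$. They lie in $P_\fN(\phi)$ by Lemma \ref{differences}. Passing to the quotient of $A$ by the submodule that they generate, we may assume that they are all zero, and we must show that $P_\fN(\phi)=0$. Note that $\theta_0$ is always invariant under $O_\fp^\times$. We have
\begin{equation}\label{Ftheta}
F_{\Phi_y}(\diag(y_1,y_2)g_n)=\varepsilon(y_2)\,\theta_n(yy_1/y_2).
\end{equation}
By \eqref{iwasawa}, the function $F_{\Phi_y}$ is therefore invariant under $t(O_\fp^\times)$. Proposition \ref{spherical} shows that $\Phi_y$ has trivial periods.
\end{proof}

\section{The $p$-adic $L$-function modulo $p$}\label{secL}

From now on $\ell=p$. We recall the construction of the $p$-adic $L$-function, and show that its values generate the period module.

\subsection{The measure of an ordinary symbol}

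Define
\[
(U_\fp\phi)(g)=\sum_{b\in O_\fp/\fp}\phi\big(g\sm{\varpi}{b}{0}{1}\big),\qquad(\sigma_\fp\phi)(g)=\phi(g\,\diag(1,\varpi)).
\]
We say that a symbol $\phi$ of level $\fN$ is \emph{ordinary at $\fp$} in the following two cases.
\begin{enumerate}
\item $\fp\mid\fN$ and $U_\fp\phi=\alpha\phi$ with $\alpha\in\cO^\times$. We then put $\phi_\alpha=\phi$ and $\fN'=\fN$.
\item $\fp\nmid\fN$ and $(U_\fp+\sigma_\fp)\phi=a_\fp\phi$ with $a_\fp\in\cO^\times$. We then let $\alpha$ be the unit root of $X^2-a_\fp X+q\varepsilon(\varpi)$, and put $\phi_\alpha=\phi-\alpha^{-1}\sigma_\fp\phi$ and $\fN'=\fN\fp$.
\end{enumerate}
In both cases $\phi_\alpha$ has level $\fN'$ and satisfies $U_\fp\phi_\alpha=\alpha\phi_\alpha$, and $P_{\fN'}(\phi_\alpha)\subseteq P_\fN(\phi)$. For $n\geq1$ and $u=1+b\varpi^n$ we have $g_n\sm{\varpi^j}{b}{0}{1}=t(u)g_{n+j}t(u^{-1})$. So for every $h\in\GL_2(\A)$,
\begin{equation}\label{dist}
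\alpha^jW_{\phi_\alpha}(hg_n)=\sum_{u\in(1+\fp^nO_\fp)/(1+\fp^{n+j}O_\fp)}W_{\phi_\alpha}(h\,t(u)g_{n+j}).
\end{equation}
It follows that the rule
\[
\cL_\fp(\phi)(y\bmod\fp^n)=\alpha^{-n}W_{\phi_\alpha}(t(y)g_n)\qquad(n\geq1)
\]
defines an $A$-valued distribution on $\Cl(\fp^\infty)$. Here $y\bmod\fp^n$ denotes the fiber over the class of $y$ in $\Cl(\fp^n)$. The $p$-adic $L$-function of a $\fp$-ordinary newform $f$ is $\cL_\fp(f)=\cL_\fp(\phi_f)$; compare \cite{Ha,Wi}.

The next lemma is analogous to an integrality theorem of Stevens over $\Q$ \cite{St}.

\begin{lemma}\label{integral}
Let $\phi$ be an $L$-valued symbol that is ordinary at $\fp$. If $h\in\GL_2(\A)$ is diagonal at $\fp$, then $W_{\phi_\alpha}(hg_n)\in P_{\fN'}(\phi_\alpha)$ for all $n\geq1$.
\end{lemma}

\begin{proof}
Each group $\Gamma_g$ is finitely generated and has finitely many orbits on $\mathbb P^1(K)$, so $D$ is a finitely generated $\Gamma_g$-module. As there are finitely many double cosets, the values of $\phi_\alpha$ form a bounded subset of $L$.

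By \eqref{dist} we may assume that $n$ is at least the exponent of $\fp$ in $\fN'$. Then Lemma \ref{differences} and \eqref{dist} give
\[
W_{\phi_\alpha}(hg_n)\equiv\alpha^{-j}q^j\,W_{\phi_\alpha}(hg_{n+j})\pmod{P_{\fN'}(\phi_\alpha)}.
\]
The right side tends to $0$ as $j\to\infty$, and every $\cO$-submodule of $L$ is closed.
\end{proof}

\subsection{Non-vanishing}

In the following proposition the coefficient module is arbitrary. In particular, it covers symbols in characteristic $p$ that do not lift to characteristic zero.

\begin{prop}\label{vanishing}
Let $\phi$ be an $A$-valued symbol of level $\fN$ that is ordinary at $\fp$. If $\cL_\fp(\phi)=0$, then $P_\fN(\phi)=0$.
\end{prop}

\begin{proof}
Suppose first that $\fp\nmid\fN$. Since $g_n\diag(1,\varpi)=\varpi g_{n-1}$, the hypothesis says that
\[
\theta_n(y)=\alpha^{-1}\varepsilon(\varpi)\,\theta_{n-1}(y)\qquad(n\geq1).
\]
Thus $\theta_n=(\varepsilon(\varpi)/\alpha)^n\theta_0$ factors through the class group, and Theorem \ref{generation} applies.

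Now suppose that $\fp\mid\fN$, so that $\theta_n=0$ for all $n\geq1$. With $\Phi_y$ as in \eqref{Phiy}, the map $(\delta,g)\mapsto\alpha^{-v(\det g)}\Phi_y(\delta,g)$ is again a $G$-symbol. It satisfies condition $(i)$ of Proposition \ref{ordinary} because $U_\fp\phi=\alpha\phi$, and condition $(ii)$ by the identity \eqref{Ftheta}. So it has trivial periods, and hence so does $\Phi_y$.
\end{proof}

\begin{cor}\label{equal}
Let $\phi$ be an $L$-valued symbol of level $\fN$ that is ordinary at $\fp$. Then the values of $\cL_\fp(\phi)$ generate $P_\fN(\phi)$, and $P_{\fN'}(\phi_\alpha)=P_\fN(\phi)$.
\end{cor}

\begin{proof}
Let $Q$ be the $\cO$-module generated by the values of $\cL_\fp(\phi)$. By Lemma \ref{integral} we have $Q\subseteq P_{\fN'}(\phi_\alpha)\subseteq P_\fN(\phi)$. Proposition \ref{vanishing}, applied to the reduction of $\phi$ with values in $L/Q$, gives $P_\fN(\phi)\subseteq Q$.
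\end{proof}

\begin{theorem}\label{main}
Let $f$ be a cuspidal newform of weight two over $K$ that is ordinary at $\fp$. The measure $\cL_\fp(f)$ takes values in $\cO$ and is non-zero modulo $\fm$. In particular, if $p\nmid\#\Delta$, then some branch of $\cL_\fp(f)$ has $\mu=0$.
\end{theorem}

\begin{proof}
The first statement is Corollary \ref{equal} for $\phi_f$. If $p\nmid\#\Delta$ and $\cO$ contains the values of the characters of $\Delta$, then taking branches identifies $\cO[[\Delta\times\Gamma]]$ with a product of copies of $\cO[[\Gamma]]$. This gives the second statement.
\end{proof}

\begin{cor}\label{special}
Suppose that $\Delta=1$. Then $\mu(\cL_\fp(f))=0$ for every $\fp$-ordinary $f$. This applies to all the pairs $(K,p)$ listed in the introduction.
\end{cor}

\begin{proof}
Only the last statement needs to be checked. The fields listed have class number one, so $\Cl(\fp^\infty)=O_\fp^\times/O_K^\times$. This group is torsion-free exactly when every root of unity in $K_\fp$ lies in $K$. The fields $\Q_2(i)$ and $\Q_5$ contain four roots of unity. The fields $\Q_2(\sqrt{-3})$, $\Q_3(\sqrt{-3})$ and $\Q_7$ contain six. The fields $\Q_2(\sqrt{-2})$, $\Q_2$ and $\Q_3$ contain two.
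\end{proof}

\section{The two-variable $p$-adic $L$-function}\label{secTWO}

In this section $(K,p)$ is $(\Q(i),5)$ or $(\Q(\sqrt{-3}),7)$, and $pO_K=\fp\fq$. We fix a generator $\pi$ of $\fq$ and use it as the uniformizer at $\fq$. The field $K$ has class number one and $O_K^\times$ maps isomorphically onto $(O_K/\fp)^\times$, so
\[
\Cl(p^\infty)=(O_\fp^\times\times O_\fq^\times)/O_K^\times\cong(1+\fp O_\fp)\times(1+\fq O_\fq)\times(O_K/\fq)^\times .
\]
The branches of a measure on this group are thus indexed by the characters $\psi$ of $(O_K/\fq)^\times$.

Let $f$ be ordinary at $\fp$ and $\fq$, with unit roots $\alpha$ and $\beta$. Let $\phi$ be the symbol obtained from $\phi_f$ by applying the construction $\phi\mapsto\phi_\alpha$ at both primes. From now on $\fN$ denotes the level of $\phi$, which is divisible by $\fp\fq$. Two applications of Corollary \ref{equal} give
\begin{equation}\label{primitive}
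P_\fN(\phi)=\cO .
\end{equation}
The two-variable $p$-adic $L$-function is the measure defined by
\[
\cL_p(f)(y\bmod\fp^n\fq^m)=\alpha^{-n}\beta^{-m}\,W_\phi\big(t(y)\,g_n\,\sm{\pi^m}{1}{0}{1}_\fq\big)\qquad(n,m\geq1),
\]
where the subscript indicates a matrix placed in the component at $\fq$.

\begin{theorem}\label{twovar}
The measure $\cL_p(f)$ takes values in $\cO$, and every branch of it has $\mu=0$.
\end{theorem}

\begin{proof}
Integrality follows from Lemma \ref{integral}. Suppose that the branch attached to $\psi$ vanishes modulo $\fm$. Then
\begin{equation}\label{branch}
\sum_{u\in(O_K/\fq)^\times}\psi(u)\,\cL_p(f)\big((x,u)\bmod\fp^n\fq\big)\in\fm
\end{equation}
for all $n\geq1$ and $x\in1+\fp O_\fp$. Here $(x,u)$ is the idele with components $x$ at $\fp$, $u$ at $\fq$, and $1$ elsewhere. An arbitrary $x\in K_\fp^\times$ can be written as $\kappa x_1$ with $\kappa\in R^\times$ and $x_1\in1+\fp O_\fp$, and then $(x,u)$ and $(x_1,\kappa^{-1}u)$ have the same class. Therefore \eqref{branch} holds for all $x\in K_\fp^\times$.

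Since $K$ has class number one, \eqref{primitive} says that the homomorphism
\[
c:\ \SL_2(K)\cap U_1(\fN)=G(O_K,\fN)\to\F,\qquad c(\gamma)=\phi(1)(\{\infty,\gamma\infty\})\bmod\fm,
\]
is non-zero. We will deduce from \eqref{branch} that $c=0$.

\emph{Step 1: a relation among conjugates of $c$.} For $b\in O_K$, put $\tau_b=\sm{\pi}{b}{0}{1}\in\GL_2(K)$. Let $u$ run over representatives in $O_K$ of $(O_K/\fq)^\times$, and for $g\in\GL_2(K_\fp)$ define
\[
\Phi(\delta,g)=\alpha^{-v(\det g)}\sum_u\psi(u)\,\phi\big(g\,(\tau_u)_\fq\big)(\delta)\ \in L/\fm .
\]
Let $J=\fN\fq R$ and $G=G(J,J)$. If $\gamma\in G$, then $\gamma$ and $\tau_u^{-1}\gamma\tau_u$ are congruent to $1$ modulo $\fN R$. It follows that $\Phi$ is a $G$-symbol on $\GL_2(K_\fp)/V_r$, where $r$ is the exponent of $\fp$ in $\fN$. It satisfies condition $(i)$ of Proposition \ref{ordinary} because $U_\fp\phi=\alpha\phi$. It satisfies condition $(ii)$ by \eqref{branch}, since $t(u)\tau_1=\tau_ut(u)$ and the center acts through a character. Hence $\Phi$ has trivial periods.

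Let $H=\SL_2(O_K,\fN^2\fq^2)$. This is a subgroup of $G$ that fixes the identity coset. For $b\in O_K$, define a homomorphism $c^{(b)}:H\to\F$ by $c^{(b)}(\gamma)=c(\tau_b^{-1}\gamma\tau_b)$. The matrix $\tau_b$ lies in $U_1(\fN)$ at every prime other than $\fq$, so
\begin{equation}\label{global}
\phi((\tau_b)_\fq)(\delta)=\phi(\tau_b)(\delta)=\phi(1)(\tau_b^{-1}\delta).
\end{equation}
The vanishing of $\Phi(\{\infty,\gamma\infty\},1)$ for $\gamma\in H$ therefore says that
\begin{equation}\label{relation}
\sum_u\psi(u)\,c^{(u)}=0 .
\end{equation}

\emph{Step 2: $c$ vanishes on $H$.} For $z\in O_K$ we have $\tau_{b+\pi z}=\tau_bn^+(z)$, so $c^{(b)}$ depends only on $b$ modulo $\fq$. We also have $\tau_{b+z}=n^+(z)\tau_b$, and $n^+(z)$ normalizes $H$. Thus
\[
c^{(b+z)}(\gamma)=c^{(b)}\big(n^+(-z)\gamma\,n^+(z)\big).
\]
It follows that the elements $\sum_b\xi_b[b]$ of the group ring $\F[O_K/\fq]$ satisfying $\sum_b\xi_bc^{(b)}=0$ form an ideal. By \eqref{relation} this ideal is non-zero. Since $O_K/\fq$ is a $p$-group and $\F$ has characteristic $p$, every non-zero ideal contains $\sum_b[b]$. So $\sum_bc^{(b)}=0$. On the other hand, \eqref{global} and the equation $U_\fq\phi=\beta\phi$ show that $\sum_bc^{(b)}=\beta\,c|_H$. As $\beta$ is a unit, $c$ vanishes on $H$.

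The homomorphism $c$ also vanishes on unipotent elements, and hence on $E(O_K,\fN)$. By Lemma \ref{dense} with $B=O_K$, we conclude that $c=0$. This is a contradiction.
\end{proof}

\begin{cor}\label{lines}
For all but finitely many $\Z_p$-extensions $K_\infty/K$, the image of every branch of $\cL_p(f)$ in $\cO[[\mathrm{Gal}(K_\infty/K)]]$ has $\mu=0$.
\end{cor}

\begin{proof}
Each branch has non-zero reduction in the unique factorization domain $\F[[\Z_p^2]]$. The kernel of the map from this ring to $\F[[\mathrm{Gal}(K_\infty/K)]]$ is a prime ideal of height one, and it determines $K_\infty$. A non-zero element lies in only finitely many such ideals.
\end{proof}

\end{document}
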